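\documentclass[reqno,11pt]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\AAA}{\mathcal A}
\newcommand{\PP}{\mathcal P}
\newcommand{\MM}{\mathcal M}
\newcommand{\gal}{\mathcal G}
\newcommand{\mm}{\mathfrak m}
\newcommand{\KK}{\mathbf K}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\ev}{\operatorname{ev}}

\begin{document}

\title{Commuting $p$-adic power series, Lubin's conjecture and arithmetic subalgebras for Hecke algebras}
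\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Commuting self-maps of a pointed space define a system of Bost--Connes type whose arithmetic subalgebra is explicit and does not depend on class field theory. We show that on the $p$-adic unit disc such a system is forced to be the Hecke system of the Tate module of a formal group. The main result is a proof of Lubin's conjecture: if a noninvertible power series over the integers of a $p$-adic field is nonzero modulo the maximal ideal, has iterates with simple roots, and commutes with an invertible series of infinite order, then both series are endomorphisms of a formal group over the same ring. There is no restriction on the field, the height or the linear coefficients.

The conjecture follows from an integrality theorem for formal group laws in any number of variables, proved by reducing invariant differential operators modulo the maximal ideal. This theorem does not involve operator algebras. It also characterizes connected $p$-divisible groups in terms of two commuting maps.
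\end{abstract}

\section*{Introduction}

The system of Bost and Connes \cite{BC} has two descriptions. It is the Hecke $C^*$-algebra of an inclusion of affine groups, and it is the crossed product obtained from the power maps acting on roots of unity. The first description gives a presentation of the algebra and a canonical dynamics. The second explains why the values of ground states generate $\Q^{\mathrm{ab}}$.

Beyond $\Q$ the two descriptions part ways. The Hecke algebras studied by Laca, Neshveyev and Trifkovi\'c \cite{LNT} are defined for every number field by elementary means. Laca, Larsen and Neshveyev \cite{LLN} showed that they have arithmetic subalgebras and fabulous ground states. These subalgebras, however, are imported from the work of Yalkinoglu \cite{Y} through the Artin map, and explicit generators for them would solve Hilbert's twelfth problem. In the other direction, Connes, Consani and Marcolli \cite{CCM} attach a system with an explicit arithmetic subalgebra to any commuting family of finite self-maps of a variety that fix a point and are unramified over it. Their construction uses only multiplication formulas, and no addition formula. Borger and de Smit \cite{BdS} take a similar approach to explicit class field theory. One may therefore hope for self-maps that do not come from a group, and hence for arithmetic subalgebras of a new kind.

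For algebraic maps this hope is limited by rigidity theorems that go back to Ritt \cite{Ritt}; see \cite{FP,JSX} for recent results on abelian points. Analytic multiplication formulas are much less constrained. At a finite place they are given by commuting power series, as in the theory of Lubin and Tate \cite{LT}, and the question becomes one raised by Lubin \cite{Lub94} in 1994. He observed that whenever a noninvertible $p$-adic power series $f$ commutes with an invertible series $u$ of infinite order, a formal group seems to be responsible. The precise statement, formulated by Sarkis \cite{Sar} and known as Lubin's conjecture, is that $f$ and $u$ are endomorphisms of a formal group when the iterates of $f$ have simple roots. This is the condition of being unramified over the base point that appears in \cite{CCM}.

Li \cite{Li} obtained the conclusion assuming in addition that the iterates of $f$ define Galois coverings. Specter \cite{Spe} proved the conjecture in height one over $\Z_p$, and Berger \cite{Ber1} proved it when every unit of the coefficient ring is the derivative of a series commuting with~$f$. Further cases are treated in \cite{LMS,Ber2,Poy}. The groups produced in these last five papers are of Lubin--Tate type. To our knowledge the conjecture has remained open in general. The purpose of this paper is to prove it, to extend it to several variables, and to derive the consequences for Hecke algebras.

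Section~\ref{sec:operators} contains the general tool, Theorem~\ref{thm:integral}. A formal group can be recovered from its invariant differential operators \cite{Die}. We consider those operators with constant coefficients in a linearizing coordinate that preserve the integral power series. Modulo the maximal ideal, each of them commutes with a power of $u$, and this forces its principal symbol to be constant. Such an operator can thus be detected at the origin, and integrality of the group law follows.

In Section~\ref{sec:lubin} we apply this to commuting maps. Theorem~\ref{thm:several} deals with any number of variables. Theorem~\ref{thm:lubin}, our main result, is Lubin's conjecture. We also treat multiple roots whose multiplicity is constant and prime to $p$.

In Section~\ref{sec:hecke} we identify the $C^*$-dynamical system of a commuting pair with a Hecke system, Theorem~\ref{thm:hecke}. We describe its equilibrium states using the results of \cite{LLN}, and we determine the class fields that its fabulous states can generate. This leads to a global obstruction, Corollary~\ref{cor:global}, which applies for instance to complex cubic fields.

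Thus, at a finite place, multiplication formulas already contain an addition formula, and the two descriptions of the Bost--Connes system agree again. Two problems are not settled here. We do not construct explicit generators for the arithmetic subalgebra of a number field, and we do not treat commuting series whose roots have arbitrary multiplicities.

\section{Invariant differential operators and formal group laws}\label{sec:operators}

Let $K$ be a finite extension of $\Q_p$, with ring of integers $\OO$, uniformizer $\pi$ and residue field~$k$. Fix $d\ge1$, write $t=(t_1,\dots,t_d)$, and put
\[
R=\OO[[t]],\qquad \bar R=k[[t]].
\]
A bar denotes reduction modulo $\pi$, and $\mm$ is the maximal ideal of $\bar R$. We write $D_i=\partial/\partial t_i$, and $D^{[\alpha]}=D^\alpha/\alpha!$ for a multi-index $\alpha$. The operators $D^{[\alpha]}$ preserve $R$, so they act on $\bar R$. The Jacobian matrix of a $d$-tuple $f$ is denoted by $Df$.

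By a \emph{self-map} we mean a tuple $f\in R^d$ with $f(0)=0$. We write $f^n$ for its $n$th iterate and $f^*g=g\circ f$. A self-map is \emph{finite} if $\bar R/(\bar f_1,\dots,\bar f_d)$ is finite dimensional, and this dimension is its \emph{degree}. Degrees multiply under composition. For $d=1$, finiteness means that $\bar f\ne0$, and the degree is the Weierstrass degree.

Recall that a commutative formal group law $F$ over $\OO$ has a unique \emph{logarithm}, that is, a tuple $L\in K[[t]]^d$ of the form $t+(\text{higher order terms})$ such that
\begin{equation}\label{eq:law}
F(x,y)=L^{-1}\big(L(x)+L(y)\big).
\end{equation}
The matrix $DL$ has entries in $R$. A self-map $f$ is an endomorphism of $F$ if and only if $L\circ f=Df(0)L$. The group has \emph{finite height} if multiplication by $p$ is finite.

Integrality of $DL$ alone does not imply integrality of \eqref{eq:law}. The following theorem shows that two symmetries make up the difference.

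\begin{theorem}\label{thm:integral}
Let $L\in K[[t]]^d$ be of the form $t+(\text{higher order terms})$, with $DL\in\Mat_d(R)$. Suppose there are self-maps $f$, $u$ and matrices $A,B\in\Mat_d(\OO)$ such that
\begin{enumerate}
\item[(i)] $L\circ f=AL$, the map $f$ is finite, and $A^n\to0$ as $n\to\infty$;
\item[(ii)] $L\circ u=BL$, the matrix $B$ lies in $\GL_d(\OO)$, and none of its eigenvalues is a root of unity.
\end{enumerate}
Then \eqref{eq:law} is a formal group law of finite height with coefficients in $\OO$, and $f$ and $u$ are endomorphisms of it.
\end{theorem}

Every commutative formal group law of finite height arises in this way, with $f$ and $u$ the multiplications by $p$ and $1+p$.

For the rest of the section we keep the assumptions of the theorem. Since $DL(0)=1$, we have $DL\in\GL_d(R)$. The components $L_1,\dots,L_d$ are coordinates on $K[[t]]$, and we let $\partial_1,\dots,\partial_d$ be the corresponding partial derivatives, so that $\partial_iL_j=\delta_{ij}$. They commute, and they preserve $R$ because their coefficients are the entries of $(DL)^{-1}$. Taylor's formula in these coordinates reads
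\begin{equation}\label{eq:taylor}
g(F(x,y))=\sum_\alpha(\partial^\alpha g)(x)\,\frac{L(y)^\alpha}{\alpha!},\qquad g\in K[[t]].
\end{equation}

We first show that $L$ is unbounded in every direction. By an \emph{arc} we mean a tuple $y\in\OO'[[s]]^d$ with $y(0)=0$, where $\OO'$ is the ring of integers of a finite unramified extension of $K$. A power series is called \emph{bounded} if its coefficients are bounded.

\begin{lemma}\label{lem:arcs}
Let $y$ and $z$ be arcs over the same ring $\OO'$.
\begin{enumerate}
\item If $\bar y=\bar z$, then $L\circ z-L\circ y$ is bounded.
\item If $L\circ y$ is bounded, then $\bar y=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have
\[
L\circ z-L\circ y=\sum_{\alpha\ne0}(D^{[\alpha]}L)(y)\,(z-y)^\alpha,
\]
the sum converging $s$-adically. If $\alpha_i\ge1$ and $e_i$ is the $i$th basis vector, then
\[
\alpha_iD^{[\alpha]}L=D^{[\alpha-e_i]}D_iL\in R^d.
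\]
With the normalization $|p|=1/p$, the coefficients of the term indexed by $\alpha$ therefore have absolute value at most $|\alpha|\,|\pi|^{|\alpha|}$. This is bounded independently of $\alpha$.

(2) Choose $n$ so large that $w=A^n(L\circ y)$ lies in $p^2\OO'[[s]]^d$. By (i) we have $L\circ f^n\circ y=w$. Formula \eqref{eq:taylor} with $x=0$ then gives
\[
f^n\circ y=L^{-1}(w)=\sum_{\alpha\ne0}(\partial^\alpha t)(0)\,\frac{w^\alpha}{\alpha!}.
\]
Here $(\partial^\alpha t)(0)\in\OO^d$, and $p^{2|\alpha|}/\alpha!$ is divisible by $p$. Hence $\bar f^n\circ\bar y=0$. Since $f^n$ is finite, a power of each $t_i$ belongs to the ideal generated by the components of $\bar f^n$. So a power of each $\bar y_i$ is zero, and $\bar y=0$.
\end{proof}

We will use the lemma together with the following observation. If an ideal $J\subset\mm$ is not $\mm$-primary, then there is an arc $y$ with $\bar y\ne0$ such that $g\circ\bar y=0$ for all $g\in J$. Indeed, $\bar R/J$ then has a quotient that is a one-dimensional complete local domain. Its normalization is $k'[[s]]$ for a finite extension $k'$ of $k$, and we lift the images of $t_1,\dots,t_d$.

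The next lemma is a rigidity property in characteristic $p$, in the spirit of \cite{Chai}.

\begin{lemma}\label{lem:invariants}
If $c\in\bar R$ and $c\circ\bar u^N=c$ for some $N\ge1$, then $c\in k$.
\end{lemma}

\begin{proof}
For $n\ge1$ let $J_n\subset\bar R$ be the ideal generated by the $d$ components $\delta_1,\dots,\delta_d$ of $\bar u^n-t$. We claim that $J_n$ is $\mm$-primary. Otherwise there is an arc $y$ with $\bar y\ne0$ and $\bar u^n\circ\bar y=\bar y$. By Lemma~\ref{lem:arcs}(1), the tuple
\[
L\circ u^n\circ y-L\circ y=(B^n-1)(L\circ y)
\]
is bounded. As $B^n-1$ is invertible over $K$, this contradicts Lemma~\ref{lem:arcs}(2).

It follows that $\delta_1,\dots,\delta_d$ is a regular sequence. In particular, it gives a basis of $J_n/J_n^2$ over $\bar R/J_n$. If $N$ divides $n$, then
\[
0=c\circ\bar u^n-c\equiv\sum_i(D_ic)\,\delta_i\pmod{J_n^2},
\]
so $D_ic\in J_n$ for all $i$.

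Since $Du(0)=B$ is invertible, $u^*$ induces an automorphism of each of the finite rings $\bar R/\mm^j$. Therefore $J_n\subset\mm^j$ when $n$ is sufficiently divisible, and we conclude that $D_ic=0$ for all $i$. As $k$ is perfect, this means that $c=c_1^p$ with $c_1\in\bar R$. The element $c_1$ is again invariant under $\bar u^N$. Repeating the argument, we see that $c$ is a $p^j$th power for every $j$, so it is constant.
\end{proof}

For $n\ge0$, let $\PP_n$ be the space of polynomials in $\partial_1,\dots,\partial_d$ of degree at most $n$ with coefficients in $K$, viewed as operators on $K[[t]]$. Put
\[
\MM_n=\{P\in\PP_n: P(R)\subset R\}.
\]
Every $P\in\PP_n$ can be written uniquely as
\begin{equation}\label{eq:expansion}
P=\sum_{|\alpha|\le n}a_\alpha D^{[\alpha]},\qquad a_\alpha\in K[[t]].
\end{equation}
Applying $P$ to the monomials $t^\alpha$ in order of increasing degree, we see that $P\in\MM_n$ if and only if all $a_\alpha$ belong to $R$. We also have $a_\alpha(0)=P(t^\alpha)(0)$. Let $I_n$ be the set of multi-indices with $|\alpha|\le n$, and define
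\[
\ev\colon\PP_n\to K^{I_n},\qquad \ev(P)=\big(P(t^\alpha)(0)\big)_{\alpha\in I_n}.
\]
If $\ev(P)=0$, then $P(g)(0)=0$ for every $g$. Taking $g=L^\alpha$ shows that $P=0$. Hence $\ev$ is a linear isomorphism, by a dimension count. The module $\MM_n$ contains all monomials in $\partial_1,\dots,\partial_d$ of degree at most $n$, and $\ev(\MM_n)\subset\OO^{I_n}$. So $\MM_n$ is a lattice in $\PP_n$.

The key point is that membership in this lattice can be tested at the origin.

\begin{proposition}\label{prop:origin}
For every $n\ge0$ we have $\ev(\MM_n)=\OO^{I_n}$.
\end{proposition}

\begin{proof}
Both sides are lattices of the same rank. By Nakayama's lemma it suffices to prove that the induced map $\MM_n/\pi\MM_n\to k^{I_n}$ is injective. So take $P\in\MM_n\setminus\pi\MM_n$ and write it as in \eqref{eq:expansion}. We have to find $\alpha$ with $\bar a_\alpha(0)\ne0$.

From $L\circ u=BL$ we get
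\[
(u^*)^{-1}\partial_i\,u^*=\sum_jB_{ji}\partial_j.
\]
Conjugation by the automorphism $u^*$ of $R$ therefore preserves $\PP_n$ and $\MM_n$. It permutes the finite set $\MM_n/\pi\MM_n$. Choose $N\ge1$ such that its $N$th power acts trivially on this set and such that $\bar B^N=1$. Then the automorphism $\theta=(\bar u^N)^*$ of $\bar R$ commutes with the operator $\bar P$ induced by $P$.

Since $P\notin\pi\MM_n$, some $\bar a_\alpha$ is nonzero. Let $r$ be the largest value of $|\alpha|$ for which this happens. For $g\in\bar R$, viewed as a multiplication operator, the commutator $[D^{[\alpha]},g]$ equals $\sum_{i:\,\alpha_i\ge1}(D_ig)D^{[\alpha-e_i]}$ up to terms of order at most $|\alpha|-2$. Hence, for $g_1,\dots,g_r\in\bar R$,
\begin{equation}\label{eq:symbol}
[\dots[[\bar P,g_1],g_2],\dots,g_r]
=\sum_{i_1,\dots,i_r}\bar a_{e_{i_1}+\dots+e_{i_r}}\,(D_{i_1}g_1)\cdots(D_{i_r}g_r).
\end{equation}
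Let $\Omega=\bigoplus_i\bar R\,dt_i$, and define an $\bar R$-multilinear form $S$ in $r$ variables on $\Omega$ by
\[
S(dt_{i_1},\dots,dt_{i_r})=\bar a_{e_{i_1}+\dots+e_{i_r}}.
\]
For $r=0$ this means $S=\bar a_0$. The form $S$ is nonzero, and the right hand side of \eqref{eq:symbol} is $S(dg_1,\dots,dg_r)$. Conjugating \eqref{eq:symbol} by $\theta$ and using multilinearity, we obtain
\begin{equation}\label{eq:equivariant}
S(\theta\eta_1,\dots,\theta\eta_r)=\theta\big(S(\eta_1,\dots,\eta_r)\big),\qquad\eta_1,\dots,\eta_r\in\Omega,
\end{equation}
where $\theta$ acts on $\Omega$ by pullback.

Now let $\omega_i\in\Omega$ be the reduction of the integral form $dL_i$. These forms are a basis of $\Omega$, and $\omega_i\equiv dt_i$ modulo $\mm\Omega$. They are fixed by $\theta$, because $L\circ u^N=B^NL$ and $\bar B^N=1$. By \eqref{eq:equivariant}, the elements $S(\omega_{i_1},\dots,\omega_{i_r})$ are fixed by $\theta$, so they are constants by Lemma~\ref{lem:invariants}. Since $S\ne0$, one of these constants is nonzero. Evaluating it at the origin gives
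\[
\bar a_{e_{i_1}+\dots+e_{i_r}}(0)=S(\omega_{i_1},\dots,\omega_{i_r})\ne0,
\]
as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:integral}]
The series $L(y)^\alpha$ has no terms of degree less than $|\alpha|$. Collecting the powers of $y$ in \eqref{eq:taylor}, we therefore get operators $P_\gamma\in\PP_{|\gamma|}$, independent of $g$, such that
\[
g(F(x,y))=\sum_\gamma(P_\gamma g)(x)\,y^\gamma,\qquad g\in K[[t]].
\]
Setting $x=0$ and $g=t^\alpha$ shows that $P_\gamma(t^\alpha)(0)$ equals $1$ if $\alpha=\gamma$ and $0$ otherwise. Thus $\ev(P_\gamma)$ is integral, and $P_\gamma\in\MM_{|\gamma|}$ by Proposition~\ref{prop:origin}. Taking $g=t_i$, we conclude that $F$ has coefficients in $\OO$. It is a formal group law with logarithm $L$, and $f$ and $u$ are endomorphisms by (i) and (ii).

Suppose that multiplication by $p$, denoted by $[p]$, is not finite. Then there is an arc $y$ with $\bar y\ne0$ and $[p]\circ y\equiv0$ modulo $\pi$. By Lemma~\ref{lem:arcs}(1), the tuple $p\,(L\circ y)=L\circ[p]\circ y$ is bounded. This contradicts Lemma~\ref{lem:arcs}(2), so $F$ has finite height.
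\end{proof}

\section{Commuting power series}\label{sec:lubin}

We now start from the self-maps and construct $L$. The construction, and the integrality of its derivative, are standard in one variable \cite{Lub94,Ber1}.

\begin{theorem}\label{thm:several}
Let $f$ and $u$ be commuting self-maps in $d$ variables whose linear parts are scalars $\lambda$ and $\mu$, respectively. Assume that
\begin{enumerate}
\item[(i)] $f$ is finite, $0<|\lambda|<1$ and $Df\in\lambda\Mat_d(R)$;
\item[(ii)] $\mu\in\OO^*$ is not a root of unity.
\end{enumerate}
Then there is a unique commutative formal group law $F$ over $\OO$ that has $f$ as an endomorphism. It has finite height, and its endomorphisms over $\OO$ are exactly the self-maps that commute with $f$.
\end{theorem}

\begin{proof}
Since $\lambda^j\ne\lambda$ for $j\ge2$, the equation $L\circ f=\lambda L$ can be solved degree by degree. It has a unique solution in $K[[t]]^d$ without constant term and with any prescribed linear part. Let $L$ be the solution with linear part $t$. If a self-map $g$ commutes with $f$, then $L\circ g$ and $Dg(0)L$ are solutions with the same linear part, so
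\begin{equation}\label{eq:commutant}
L\circ g=Dg(0)L.
\end{equation}
In particular, $L\circ u=\mu L$.

Put $U=\lambda^{-1}Df\in\Mat_d(R)$, so that $U(0)=1$. Differentiating $L\circ f=\lambda L$ gives
\[
DL=(DL\circ f)\,U.
\]
Let $X_j$ be the homogeneous part of $DL$ of degree $j$, so $X_0=1$. For $j\ge1$, the part of degree $j$ of the right hand side is $\lambda^jX_j$ plus an expression in $X_0,\dots,X_{j-1}$ with coefficients in $\OO$. Since $1-\lambda^j$ is a unit, induction shows that $DL\in\Mat_d(R)$.

Theorem~\ref{thm:integral} now applies with $A=\lambda$ and $B=\mu$, and gives $F$. The logarithm of any formal group law having $f$ as an endomorphism must equal $L$, which proves uniqueness. Finally, a self-map commuting with $f$ is an endomorphism by \eqref{eq:commutant}, and the converse holds because $\lambda$ is a scalar.
\end{proof}

For a formal group law with logarithm $L$, the Jacobian matrix of $[p]$ is $p\,(DL\circ[p])^{-1}DL$, which is divisible by $p$. We thus obtain a description of formal group laws of finite height, and so of connected $p$-divisible groups \cite{Tate}, that makes no reference to addition.

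\begin{corollary}
The map $F\mapsto([p],[1+p])$ is a bijection from the set of $d$-dimensional commutative formal group laws of finite height over $\OO$ onto the set of commuting pairs of self-maps $(f,u)$ with linear parts $p$ and $1+p$ such that $f$ is finite and $Df\equiv0$ modulo $p$.
\end{corollary}

We come to Lubin's conjecture. Fix an algebraic closure $\bar K$ of $K$. Roots of power series are always taken in the open unit disc of $\bar K$. By the Weierstrass preparation theorem, a nonzero element of $\OO[[t]]$ has finitely many roots, and it has none if and only if it is a constant times a unit.

\begin{theorem}\label{thm:lubin}
Let $f,u\in t\OO[[t]]$ be power series in one variable such that $f\circ u=u\circ f$. Assume that $f$ is not invertible under composition, that $\bar f\ne0$, and that $u$ is invertible and of infinite order. If all iterates of $f$ have simple roots, then $f$ and $u$ are endomorphisms of a unique formal group law over $\OO$, and this group has finite height.
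\end{theorem}

\begin{proof}
We verify the assumptions of Theorem~\ref{thm:several}. Put $\lambda=f'(0)$ and $\mu=u'(0)$. Then $|\lambda|<1$, and $\lambda\ne0$ because $0$ is a simple root of $f$. Identity \eqref{eq:commutant} used only these two facts, so $L\circ u=\mu L$. If $\mu^n=1$, it follows that $u^n=t$. Hence $\mu$ is not a root of unity.

It remains to show that $f'$ has no roots, for then $f'$ is $\lambda$ times a unit. The argument is due to Lubin \cite{Lub94}. Differentiating the commutation relation gives
\[
(f'\circ u)\,u'=(u'\circ f)\,f',
\]
and $u'$ is a unit. So $u$ permutes the finitely many roots of $f'$. Suppose $x$ is one of them, and choose $n\ge1$ with $u^n(x)=x$. Then all the points $f^j(x)$ are roots of the nonzero series $u^n-t$, so they form a finite set. But $|f(z)|<|z|$ for every nonzero $z$ in the disc. Hence $f^j(x)=0$ for some $j\ge1$. Since $f'(x)=0$, the point $x$ is a multiple root of $f^j$, which is a contradiction.
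\end{proof}

The assumption on the roots is necessary, since the derivative of a nonzero endomorphism of a one-dimensional formal group is a constant times a unit. The theorem also determines the commutant of $f$ as soon as it is large enough to contain $u$.

\begin{corollary}
Let $f\in t\OO[[t]]$ be noninvertible, with $\bar f\ne0$, and assume that all its iterates have simple roots. Then either only finitely many invertible series in $t\OO[[t]]$ commute with $f$, or $f$ is an endomorphism of a formal group. In the second case the linear coefficients of the series in $t\OO[[t]]$ commuting with $f$ form a $\Z_p$-subalgebra of $\OO$.
\end{corollary}

\begin{proof}
By \eqref{eq:commutant}, the map $g\mapsto g'(0)$ embeds the group of invertible series commuting with $f$ into $\OO^*$. If this group is infinite, it contains an element of infinite order, as $K$ has only finitely many roots of unity. Now apply Theorems~\ref{thm:lubin} and~\ref{thm:several}.
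\end{proof}

\begin{remark}
The series $u$ cannot be dispensed with. For $f=p^2t+t^{p^2}$ the iterates have simple roots and $L'$ is integral. But $L=t+at^{p^2}+\cdots$ with $|a|=p^2$, while $\binom{p^2}{p}$ is divisible by $p$ only once. So \eqref{eq:law} is not integral.
\end{remark}

Multiple roots occur for quotients of formal groups, such as those given by Chebyshev polynomials. In the following case they can be removed by a substitution.

\begin{corollary}\label{cor:multiple}
Let $f$ and $u$ be as in Theorem~\ref{thm:lubin}, but replace the assumption of simple roots by the following: $f'(0)\ne0$, and all nonzero roots of all iterates of $f$ have the same multiplicity $m$, which is prime to $p$. Then, over the integers of a finite extension of $K$, there are endomorphisms $\tilde f$ and $\tilde u$ of a formal group of finite height such that
\[
f(s^m)=\tilde f(s)^m\quad\text{and}\quad u(s^m)=\tilde u(s)^m.
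\]
\end{corollary}

\begin{proof}
Write $f=tQ^mw_1$ and $u=tw_2$, where $Q\in\OO[t]$ is a nonconstant distinguished polynomial and $w_1,w_2$ are units. As $p\nmid m$, these units become $m$th powers after a finite extension of $K$. Put
\[
\tilde f(s)=s\,Q(s^m)\,w_1^{1/m}(s^m),\qquad \tilde u(s)=s\,w_2^{1/m}(s^m).
\]
The series $\tilde f\circ\tilde u$ and $\tilde u\circ\tilde f$ have the same $m$th power and the same nonzero linear coefficient, so they are equal. The identity $\tilde f^n(s)^m=f^n(s^m)$ shows that the iterates of $\tilde f$ have simple roots. Hence Theorem~\ref{thm:lubin} applies to $\tilde f$ and $\tilde u$.
\end{proof}

\section{Hecke algebras, arithmetic subalgebras and fabulous states}\label{sec:hecke}

Let $f$ and $u$ be as in Theorem~\ref{thm:several}. By the proof of Theorem~\ref{thm:lubin}, this includes every pair considered in Lubin's conjecture. We first attach a $C^*$-dynamical system to the pair, following \cite{CCM} and using the groupoid notation of \cite{LLN}. No group law is needed for this. Bost--Connes systems of local fields defined through class field theory are studied in \cite{Tak}.

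Let $q$ be the degree of $f$, and let $\Lambda_n$ be the set of zeros of $f^n$ in the open unit polydisc over~$\bar K$. The algebra $R/(f^n)$ is free of rank $q^n$ over $\OO$. It becomes \'etale over $K$, since $\det Df^n$ is $\lambda^{nd}$ times a unit. Thus $|\Lambda_n|=q^n$. Put $\Lambda=\bigcup_n\Lambda_n$ and
\[
X=\{(x_n)_{n\in\Z}: x_n\in\Lambda,\ f(x_{n+1})=x_n\ \text{for all }n,\ x_n=0\ \text{for }n\ll0\}.
\]
The maps $f$ and $u$ act on $X$ coordinatewise by commuting bijections, which defines an action of $\Z^2$. The subset $Y=\{x: x_0=0\}=\varprojlim\Lambda_n$ is profinite. We topologize $X$ so that $Y$ is compact and open and $\Z^2$ acts by homeomorphisms.

Consider the groupoid and the $C^*$-algebra
\[
\Z^2\boxtimes Y=\{(\gamma,x)\in\Z^2\times Y:\gamma x\in Y\},\qquad
\mathfrak A=C^*(\Z^2\boxtimes Y)=1_Y\big(\Z^2\ltimes C_0(X)\big)1_Y.
\]
The homomorphism $N(a,b)=q^a$, where $(a,b)$ acts as $f^a\circ u^b$, defines a dynamics $\sigma$ by
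\[
\sigma_s(c)(\gamma,x)=N(\gamma)^{is}c(\gamma,x).
\]
Let $v$ and $w$ be the characteristic functions of $\{(1,0)\}\times Y$ and $\{(0,1)\}\times Y$. They are an isometry and a unitary, respectively.

The Galois group $\gal(\bar K/K)$ acts on $X$, commuting with $\Z^2$. It therefore acts on $(\mathfrak A,\sigma)$ by
\[
(\tau(g)c)(\gamma,x)=c(\gamma,g^{-1}x).
\]
Fix an embedding $\bar K\subset\C$. The \emph{arithmetic subalgebra} $\AAA\subset\mathfrak A$ consists of the locally constant compactly supported functions $c\colon\Z^2\boxtimes Y\to\bar K$ such that
\[
c(\gamma,gx)=g(c(\gamma,x))\quad\text{for all }g\in\gal(\bar K/K).
\]
The equivariant functions on $\Lambda_n$ form the algebra $K\otimes R/(f^n)$. Hence $\AAA$ has explicit generators over $K$: the elements $v$, $v^*$, $w$, $w^*$ and the coordinates of the maps $x\mapsto x_n$.

\begin{theorem}\label{thm:hecke}
There is a Hecke pair $(G,\Gamma)$, with $G=\Q_p^h\rtimes\Z^2$ and $\Gamma=\Z_p^h$ for some $h\ge1$, such that the following hold.
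\begin{enumerate}
\item The system $(\mathfrak A,\sigma)$ is isomorphic to the Hecke $C^*$-algebra $C^*_r(G,\Gamma)$ with its modular dynamics. The symmetries $\tau(g)$ are induced by automorphisms of the pair.
\item The span of $\AAA$ over $\bar K$ is the Hecke algebra of $(G,\Gamma)$ with coefficients in $\bar K$. It is generated by $v$, $v^*$, $w$, $w^*$ and unitaries $e_r$, $r\in\Q_p^h/\Z_p^h$, that satisfy
\[
e_re_{r'}=e_{r+r'},\qquad ve_rv^*=\frac1q\sum_{r':\,r'\circ f=r}e_{r'},\qquad we_rw^*=e_{r\circ u^{-1}}.
\]
Here $\Q_p^h/\Z_p^h$ is the character group of $Y$ for a group structure on $Y$.
\item The algebra $\AAA$ is the fixed point algebra of the semilinear Galois action that fixes $v$, $v^*$, $w$, $w^*$ and sends $e_r$ to $e_{\chi(g)\,r\circ g^{-1}}$, where $\chi$ is the cyclotomic character.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $F$ be the formal group given by Theorem~\ref{thm:several}, with height $h$ and Tate module $T\cong\Z_p^h$. Put $V=T\otimes\Q$. An endomorphism of $F$ is determined by its linear part, so $V$ is a vector space over the field $\Q_p(\lambda,\mu)\subset K$, with $f$ and $u$ acting as $\lambda$ and $\mu$. In particular, $f^n\to0$ on~$T$ and $f$ is invertible on $V$.

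The group $\Lambda_n$ is the kernel of $f^n$. It is identified with $f^{-n}T/T$, and then with $T/f^nT$ by applying $f^n$. Under these identifications $f\colon\Lambda_{n+1}\to\Lambda_n$ becomes the quotient map. We obtain homeomorphisms $Y\cong T$ and $X\cong V$ that respect the actions of $\Z^2$ and $\gal(\bar K/K)$. Both actions are now linear.

Let $\hat V\cong\Q_p^h$ be the Pontryagin dual of $V$. Put $G=\hat V\rtimes\Z^2$, and let $\Gamma\subset\hat V$ be the annihilator of $T$. This is a compact open subgroup of $G$, so $(G,\Gamma)$ is a Hecke pair. Let $e_\Gamma\in C^*_r(G)$ be the corresponding projection. Rescaling double cosets by the square root of the modular function identifies the Hecke algebra with $e_\Gamma C_c(G)e_\Gamma$, and $C^*_r(G,\Gamma)$ with $e_\Gamma C^*_r(G)e_\Gamma$; see \cite{Tz,LLN08}.

The Fourier transform gives $C^*_r(G)\cong\Z^2\ltimes C_0(V)$ and sends $e_\Gamma$ to $1_T$. Since $[T:fT]=q$ and $uT=T$, the modular dynamics becomes $\sigma$. The sign is fixed by requiring that the canonical state, which corresponds to the Haar measure of $T$, be a KMS$_1$-state. The Galois group acts on $\hat V$ by automorphisms that preserve $\Gamma$ and commute with $\Z^2$. This proves (1).

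For $r\in\hat V/\Gamma=\hat T$, the double coset of $r$ is mapped to the character $e_r$ of $T$. These characters take values in the $p$-power roots of unity, and they span the locally constant $\bar K$-valued functions on $T$. So the Hecke algebra over $\bar K$ is mapped onto the algebra of locally constant compactly supported $\bar K$-valued functions on $\Z^2\boxtimes Y$. By Galois descent this algebra is the $\bar K$-span of $\AAA$. The element $ve_rv^*$ is the function equal to $e_r\circ f^{-1}$ on $fT$ and to zero elsewhere. Its expansion in characters is the second relation in (2), and the other two relations are clear.

Finally, $\AAA$ is by definition the fixed point algebra of the action $c\mapsto g\circ(\tau(g)c)$. Since $g$ raises $p$-power roots of unity to the power $\chi(g)$, this is the action described in (3).
\end{proof}

Part (3) has the same shape as the description of the arithmetic subalgebra in \cite[Theorem~3.3]{LLN}. Here, however, the Galois action comes from the roots of $f$, and the Artin map is not used. The equilibrium states also follow the pattern found in \cite{LLN}. Put
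\[
Y_0=Y\setminus fY=\{x\in Y:x_1\ne0\}.
\]

\begin{proposition}\label{prop:states}
For the system $(\mathfrak A,\sigma)$ we have the following.
\begin{enumerate}
\item For $0<\beta<\infty$, the KMS$_\beta$-states correspond to the $u$-invariant probability measures on~$Y_0$.
\item The ground states correspond to the states of $\Z\ltimes C(Y_0)$. The extremal ground states that are invariant under the dual coaction of $\Z^2$ are the states $\varphi_x(c)=c(0,x)$, $x\in Y_0$.
\item The states $\varphi_x$ are fabulous in the following sense: $\varphi_x(\AAA)$ is the field $K(x)$ generated by the coordinates of $x_1,x_2,\dots$, and
\[
\varphi_x(\tau(g)c)=g^{-1}(\varphi_x(c))\quad\text{for }c\in\AAA\text{ and }g\in\gal(\bar K/K).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
The action of $\Z^2$ on $V\setminus\{0\}$ is free, since $\lambda^a\mu^b\ne1$ for $(a,b)\ne(0,0)$. By \cite[Theorem~1.3]{Nes}, a KMS$_\beta$-state is given by a probability measure $\nu$ on $Y$ that each $\gamma$ scales by $N(\gamma)^{-\beta}$, together with traces on the isotropy groups. Such a measure gives no mass to $0$, so the traces play no role. As $Y\setminus\{0\}$ is the disjoint union of the sets $f^aY_0$, $a\ge0$, the map $\nu\mapsto(1-q^{-\beta})^{-1}\nu|_{Y_0}$ is the bijection in (1).

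By \cite[Theorem~1.9]{LLN}, the ground states correspond to the states on the $C^*$-algebra of the reduction of the groupoid to the set $Y\setminus\bigcup_{N(\gamma)>1}\gamma Y=Y_0$. This algebra is $\Z\ltimes C(Y_0)$. Its states that are invariant under the dual coaction are given by probability measures on $Y_0$. Since the action is free, such a state is pure exactly when the measure is a point mass. This proves (2).

Part (3) follows from the definition of $\AAA$ and the description of its generators.
\end{proof}

We can now say which class fields are obtained in one variable. We use Tate's theorem \cite{Tate} that $\End(F)$ coincides with the ring of Galois equivariant endomorphisms of the Tate module.

\begin{theorem}\label{thm:classfields}
Assume that $d=1$.
\begin{enumerate}
\item If $K(\Lambda)/K$ is abelian, then its Galois group is a $p$-adic Lie group of dimension $h$, and $h$ divides $[K:\Q_p]$.
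\item If $\Q_p(\lambda,\mu)=K$ and $q=|\OO/\lambda\OO|$, then $\varphi_x(\AAA)=K(\Lambda)$ for every $x\in Y_0$. This field is a Lubin--Tate extension of $K$, so its compositum with the maximal unramified extension is $K^{\mathrm{ab}}$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Let $x\in T$ be nonzero. Since $|f(z)|\le|z|\max(|\lambda|,|z|)$, we have $|x_n|\to1$. For $|z|$ close to $1$ we have $|f(z)|=|z|^q$. Hence there is $C>0$ such that $|x_n|=|\pi|^{Cq^{-n}}$ for all large $n$, and so $[K(x_n):K]\ge q^n/C$. The Galois orbit of $x$ thus meets at least $q^n/C$ of the $q^n$ cosets of $f^nT$. Being closed, it has positive Haar measure.

In particular, every nonzero orbit spans $V$, so $V$ is irreducible. If the Galois action is abelian, the $\Q_p$-algebra that it generates is a field $E$, and $V$ is one-dimensional over $E$. The image of the Galois group is a compact subgroup of $E^*$ of positive measure. It is therefore open, of dimension $[E:\Q_p]=h$. By Tate's theorem $E\subset\End(F)\otimes\Q$, and this algebra embeds into $K$ by taking linear coefficients. So $h$ divides $[K:\Q_p]$.

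(2) Now $V$ is a vector space over $K$, and $q=[T:\lambda T]=|\OO/\lambda\OO|^{\dim_KV}$. Hence $\dim_KV=1$. The Galois group acts by scalars, so $K(x)=K(\Lambda)$ for every nonzero $x$.

The lattice $\OO T\subset V$ is Galois invariant. The quotient of $F$ by the corresponding finite subgroup is a formal group over $\OO$ with Tate module $\OO T$, see \cite{Lub67}. By Tate's theorem it is a formal $\OO$-module. Its Tate module has rank one over $\OO$, so it is a Lubin--Tate group. Its torsion points generate the same field as those of $F$, and the last claim is the main theorem of \cite{LT}.
\end{proof}

We finish by returning to number fields. Let $\KK$ be a number field with a single prime $\mathfrak p$ above $p$, and let $H_\infty$ be its maximal abelian extension unramified at all finite places other than $\mathfrak p$. An explicit description of the arithmetic subalgebra of \cite{LLN} would, in particular, give generators for $H_\infty$. For $\Q$ and for imaginary quadratic fields of class number one, such generators come from the division points of a formal group, up to finite extensions. For the following fields no commuting pair of power series with simple roots can play this role.

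\begin{corollary}\label{cor:global}
Assume that $\KK$ has infinitely many units and at most one real place, and let $K=\KK_{\mathfrak p}$. Then for no pair $(f,u)$ over $\OO$ as in Theorem~\ref{thm:lubin} is $K(\Lambda)$ a subfield of finite index in $KH_\infty$.
\end{corollary}

\begin{proof}
Let $n=[\KK:\Q]=[K:\Q_p]$. By class field theory, the inertia group at $\mathfrak p$ has finite index in $\gal(H_\infty/\KK)$, and it is the quotient of $\OO^*$ by the closure of the totally positive units. Let $\delta$ be the dimension of this closure. Then $\gal(KH_\infty/K)$ has dimension $n-\delta$.

We have $\delta\ge1$, since there is a unit of infinite order. On the other hand, $\delta$ is at most the rank of the unit group, which is less than $n/2$ because there is at most one real place. Thus $n/2<n-\delta<n$, and $n-\delta$ does not divide $n$. The result follows from Theorem~\ref{thm:classfields}(1).
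\end{proof}

\end{document}
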